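# Conformal classes in which the Q-curvature must change sign

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gover showed that a nontrivial kernel of the critical GJMS operator forbids certain functions from being Q-curvatures, and asked whether it can forbid the constants. We show that it can, on every closed manifold of every even dimension $n\ge4$. The total Q-curvature can be prescribed arbitrarily if $n\ge6$, and arbitrarily below its supremum if $n=4$. We also determine Gover's set of forbidden functions exactly.

## 1. Introduction

Let $M$ be a closed connected manifold of dimension $n=2m\ge4$. Branson's Q-curvature and the critical GJMS operator $P_g=\Delta^m+\cdots$ satisfy
$$Q_{e^{2\omega}g}=e^{-n\omega}(Q_g+P_g\omega),\qquad P_{e^{2\omega}g}=e^{-n\omega}P_g .$$
The kernel $\mathcal N(P)\supseteq\mathbb R$, the functional $\mathcal Q(u)=\int uQ_g\,d\mu_g$ on $\mathcal N(P)$, and the total Q-curvature $k(g)=\mathcal Q(1)$ depend only on the conformal class $c$. Let $\mathcal N(\mathcal Q)$ be the kernel of $\mathcal Q$, and let $\sigma$ be the total Q-curvature of the round sphere.

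### Previous results

Gover [10] introduced the set $\mathcal F$ of functions that are not $L^2(g)$-orthogonal to $\mathcal N(\mathcal Q)$ for any $g\in c$. No element of $\mathcal F$ is a Q-curvature in $c$. His main theorem shows that if $\mathcal N(P)\neq\mathbb R$, then $\mathcal F$ meets $\mathcal N(P)$ and has infinite-dimensional span. He left two questions open, the second suggested by Malchiodi [16].

1. If $k\ne0$, can $\mathcal N(\mathcal Q)$ contain a nonzero nonnegative function?
2. If $k=0$, can $\mathcal Q$ be nonzero?

A positive answer to either gives a conformal class with no metric of constant Q-curvature.

Metrics of constant Q-curvature do exist when $\mathcal N(P)=\mathbb R$ and $k\notin\{\sigma,2\sigma,\dots\}$. This is due to Djadli–Malchiodi [5] and Ndiaye [19], following Chang–Yang [3]. Fardoun–Regbaoui [6] proved existence with a nontrivial kernel when $P\ge0$, $k<0$ and $\mathcal N(\mathcal Q)$ satisfies a sign condition.

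Gover and Malchiodi extended the obstruction to noncritical Q-curvatures [2, Appendix]. For the noncritical fourth-order Q-curvature in dimensions $n\geq5$, Hang [12] reports classes with no metric of positive, negative or zero Q-curvature (his reference [Z], which I have not seen). For the critical Q-curvature studied here, I know of no earlier answer to either question.

### New results

Put $k^*(M)=\sup_g k(g)$.

**Theorem A.** *Let $M$ be any closed connected manifold of even dimension $n\geq 4$. Let $K$ be any real number if $n\ge6$, and any number less than $k^*(M)$ if $n=4$. For every $R>0$ there are a conformal class $c$ on $M$ with total Q-curvature $K$ and a function $u\in\mathcal N(P)$ such that*
$$\mathcal Q(u)>R\,\sup|u| .$$

Take $R>|K|$. Then the theorem has the following consequences.

* Every $g\in c$ has $\int|Q_g|\,d\mu_g>R>|\int Q_g\,d\mu_g|$. So **the Q-curvature of every metric in $c$ changes sign**, and none is constant.
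* The function $1-Ku/\mathcal Q(u)$ is strictly positive and lies in $\mathcal N(\mathcal Q)$. This answers Question 1 on every $M$.
* The choice $K=0$ answers Question 2 on every $M$ with $n\ge6$, and on every four-manifold with $k^*>0$, such as $S^4$.
* There is no manifold on which the kernel hypothesis of [5, 19] can be dropped.

The strict inequality for $n=4$ cannot be relaxed in general. On $S^4$ the value $k^*=16\pi^2$ is attained only by round conformal structures.

Two more elementary results show how far the obstruction reaches. They hold for every conformal class $c$ and every $f\in C^\infty(M)$.

**Theorem B.** *(i) $f\in\mathcal F$ if and only if some $u\in\mathcal N(\mathcal Q)$ has $uf\ge0$ and $uf\not\equiv0$.*

*(ii) There exist $g\in c$ and a smooth $\rho>0$ with $Q_g=\rho f$ if and only if every $u\in\mathcal N(P)$ with $uf\ge0$ satisfies $\mathcal Q(u)>0$ when $uf\not\equiv0$, and $\mathcal Q(u)=0$ when $uf\equiv0$.*

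**Theorem C.** *If $f$ changes sign, then $f\circ\Phi=Q_g$ for some diffeomorphism $\Phi$ and some $g\in c$.*

Theorem C follows the method of Kazdan–Warner [15]; see [4] for related results. For the classes of Theorem A with $R>|K|$, the Q-curvatures are therefore, up to diffeomorphism, exactly the sign-changing functions.

To prove Theorem A we use metrics whose kernel persists under perturbation. Connected sums with spheres then add almost point-like masses of Q-curvature at chosen values of a null function.

## 2. Preliminaries

All manifolds called $M$ or $Y_a$ are closed and connected. Spaces of metrics carry the $C^\infty$ topology, and $\Delta\geq0$. We use the following known facts.

**(F1)** $P$ is natural and self-adjoint, and $P=d^*Sd$ with $S$ a natural differential operator of order $n-2$ [1, 7, 8].

**(F2)** If $\mathrm{Ric}=(n-1)ag$, then [9]
$$Q=(n-1)!\,a^m,\qquad P=\prod_{j=1}^m\Big(\Delta+\tfrac a4(n+2j-2)(n-2j)\Big).$$

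**(F3)** Some metric on $S^n$ has $k<\sigma$. Indeed the round metric is critical for $k$, with negative second variation on nonzero transverse traceless tensors (Møller–Ørsted; see [18]).

**(F4)** If $n=4$, then $k(g)=8\pi^2\chi(M)-\frac14\int|W|^2d\mu$, and
$$\int uPu\,d\mu=\int\Big((\Delta u)^2+\tfrac23\mathrm{Scal}\,|du|^2-2\,\mathrm{Ric}(\nabla u,\nabla u)\Big)d\mu .$$

**(F5)** The standard smooth $S^4$ contains five disjoint tori, with trivial normal bundles, whose complement has a complete hyperbolic metric of finite volume (Ivanšić [13]; see also [17]).

Consider the form $E_g(u,v)=\int uP_gv\,d\mu_g$ on $\mathcal H=H^m/\mathbb R$. It is a compact perturbation of a coercive form, so it has finite index $i(g)$ and finite nullity $\nu(g)=\dim\mathcal N(P_g)-1$. Call $g$ *nondegenerate* if $\nu(g)=0$. The round sphere is nondegenerate by (F2).

### Reductions

Let $\psi=(\psi_1,\dots,\psi_d)$, $d\ge0$, be linearly independent smooth densities of integral zero. Put $\ell(u)=(\int u\psi_i)_i\in\mathbb R^d$. For $(u,b)\in\mathcal H\times\mathbb R^d$ consider the system
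$$P_gu\,d\mu_g=b\cdot\psi,\qquad \ell(u)=w. \tag{1}$$
Call $\psi$ a *reduction* for $g$ if the only solution with $w=0$ is zero. Equivalently, $E_g$ is nondegenerate on $\ker\ell$. In that case (1) has a unique solution $u=U_gw$, $b=B_gw$ for each $w$.

The matrix $B_g$ represents $E_g$ on the image of $U_g$, which is an $E_g$-orthogonal complement of $\ker \ell$. Hence
$$\mathcal N(P_g)/\mathbb R=U_g(\ker B_g),\qquad i(g)=\operatorname{ind}(E_g|_{\ker\ell})+\operatorname{ind}B_g. \tag{2}$$
The metrics for which $\psi$ is a reduction form an open set. On this set $B_g$ and $U_gw\in C^\infty/\mathbb R$ are continuous in $g$, and $\operatorname{ind}(E_g|_{\ker\ell})$ is locally constant.

Every $g$ has a reduction of size $d=\nu(g)$ supported away from any given finite set: choose $\psi$ so that $\ell$ is an isomorphism on $\mathcal N(P_g)/\mathbb R$. For this choice $B_g=0$.

### Crossings

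Along a line segment of metrics, the locally defined matrices $B_g$ are real analytic. So $\nu$ equals its minimum over the segment at all but finitely many points.

Let $\nu_0(M)$ be the minimum of $\nu$ over all metrics on $M$, and call $g$ *regular* if $\nu(g)=\nu_0(M)$. The regular metrics are open, and they are dense by the preceding remark. By (2), $i$ is locally constant on them.

Call $g$ a *crossing* if every neighbourhood of $g$ contains two regular metrics of different index. A crossing has $\nu\geq1$. We need two properties.

**(C1)** *A connected set of metrics that contains two regular metrics of different index contains a crossing.* Indeed, away from the crossings, the index of nearby regular metrics is a well-defined locally constant function.

**(C2)** *Arbitrarily close to a crossing $g$ there are segments $g^t$, $t\in[0,1]$, whose endpoints are regular and of different index, with $g^t=g$ at finitely many prescribed points.* To arrange the last condition, pull the endpoints back by diffeomorphisms close to the identity.

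## 3. Connected sums

Let $Y_0$ have distinct marked points $p_1,\dots,p_l$, and let $Y_a$ have one marked point $q_a$ for $1\le a\le l$. For $0\le a\le l$, let $g_a(z)$ be metrics on $Y_a$ depending continuously on $z$ in a compact cube, with values at the marked points independent of $z$. Let $\psi^a$ be a reduction for all the $g_a(z)$, supported away from the marked points.

Around each marked point choose coordinates $x$ in which the metric at $0$ is Euclidean. Choose a smooth $\varrho>0$ on the punctured manifolds, equal to $|x|$ near the punctures, and put $\tau=-\log|x|$. On each end, $\hat g_a=\varrho^{-2}g_a$ differs from the standard cylinder metric by $O(e^{-\tau})$, with all derivatives.

Use a fixed cutoff on $L-2\le\tau\le L-1$ to make the ends exactly cylindrical. Cut them at $\tau=L$ and join the end at $p_a$ to the end at $q_a$. This gives metrics $G_L(z)$ on $Y_0\#\cdots\#Y_l$, with uniformly bounded local geometry.

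**Proposition 1.** *As $L\to\infty$:*

*(a) $k(G_L)\to k(g_0)+\sum_{a\ge1}(k(g_a)-\sigma)$, uniformly in $z$.*

*(b) For large $L$, $\psi=(\psi^0,\dots,\psi^l)$ is a reduction for all $G_L(z)$, and $B_{G_L}\to\bigoplus_aB_{g_a}$ uniformly in $z$.*

*(c) Let $G_j=G_{L_j}(z_j)$ with $L_j\to\infty$ and $z_j\to z$. Suppose $B_{G_j}w=0$ for a fixed $w=(w^0,\dots,w^l)$. Choose representatives $v_a$ of $U_{g_a(z)}w^a$ with $v_a(q_a)=v_0(p_a)$. Then $v_a\in\mathcal N(P_{g_a(z)})$, and along a subsequence there are $u_j\in\mathcal N(P_{G_j})$ with*
$$\sup|u_j|\to\max_a\sup|v_a|,\qquad \mathcal Q(u_j)\to\mathcal Q(v_0)+\sum_{a\ge1}\big(\mathcal Q(v_a)-\sigma v_a(q_a)\big).$$

*Proof.* All constants below are independent of $L$ and $z$.

**Step 1: decay along the necks.** Write $G=G_L(z)$, and suppose that
$$P_Gu\,d\mu_G=b\cdot\psi,\qquad \sup|du|+|b|\le1. \tag{3}$$
Interior elliptic estimates, applied to $u$ minus a local constant, bound all derivatives of $du$. Fix a neck, and let $N_s$ be the region $\tau\ge s$ in both of its halves.

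If $\phi\in C_c^\infty(\mathbb R^n)$ is constant near $0$, the Hardy–Rellich inequalities for the derivatives of $\phi$ give
$$\int|\nabla^m\phi|^2dx\ge c\sum_{j=1}^m\int|x|^{2j-n}|\nabla^j\phi|^2dx .$$
They apply because $m-j<n/2$. By conformal invariance, this says that $E(\phi,\phi)\ge c\|d\phi\|_{H^{m-1}}^2$ on the standard cylinder whenever $d\phi$ has compact support.

By (F1), $E(u,v)$ is the integral of a local bilinear expression in the derivatives of $du$ and $dv$ of order at most $m-1$. So the same inequality holds for $E_G$ when $d\phi$ is supported in $N_{s_0}$, for a large fixed $s_0$. We may assume that $\psi$ vanishes on $N_{s_0}$.

Put $e(s)=\|du\|^2_{H^{m-1}(N_s)}$. For $s_0\le s\le L-2$, define $\phi$ as follows. On $N_{s+1}$ it equals $u$. On each of the two collars of $N_s\setminus N_{s+1}$, cut $u$ off to its mean on that collar. Extend by these two constants, which is possible because the neck separates the manifold.

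We have $E_G(u,\phi)=0$, since $\phi$ is constant on the support of each $\psi_i$. The integrand of $E_G(\phi-u,\phi)$ is supported in the collars. So Poincaré's inequality gives
$$c\,e(s+1)\le E_G(\phi,\phi)=E_G(\phi-u,\phi)\le C\big(e(s)-e(s+1)\big).$$
The right side is uniformly bounded, so $e(s_0)\le C$. Also $e(s+1)\le\frac{C}{C+c}e(s)$. By elliptic estimates there is $\gamma>0$ such that, on the necks,
$$|\nabla^ru|\le C_re^{-\gamma\tau}\qquad(r\ge1). \tag{4}$$

**Step 2: limits.** Take solutions $(u_j,b_j)$ of (3) with $L_j\to\infty$ and $z_j\to z$, normalized at a fixed unmarked point of $Y_0$. By (4) they are uniformly bounded. Along a subsequence, $b_j\to b$, and $u_j\to v_a$ smoothly on compact subsets of each punctured $Y_a$. Away from the marked points, $P_{g_a}v_a\,d\mu_{g_a}=b^a\cdot\psi^a$.

Estimate (4) also gives the following.

* The $v_a$ extend continuously, with $v_a(q_a)=v_0(p_a)$.
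* $\sup|u_j|\to\max_a\sup|v_a|$.
* If every $v_a$ is constant, then $\sup|du_j|\to0$.
* Near a marked point, $|\partial^rv_a|\le C|x|^{\gamma-r}$ for $1\le r\le n$.

By the last bound, the derivatives of order at most $n$ are integrable and agree with the distributional ones. So the equation holds on all of $Y_a$, and $v_a$ is smooth.

**Step 3: proof of (b).** For large $L$, all solutions of (1) for $G_L(z)$ satisfy $\sup|du|+|b|\le C|w|$. Otherwise there is a sequence with $\sup|du_j|+|b_j|=1$ and $w_j\to0$. Its limits solve (1) on each $Y_a$ with $w^a=0$. Then $b=0$ and every $v_a$ is constant, which contradicts Step 2.

So $\psi$ is a reduction. For fixed $w$, apply Step 2 to $U_{G_j}w$. Every subsequential limit satisfies $v_a=U_{g_a(z)}w^a$ modulo constants, and $b^a=B_{g_a(z)}w^a$. This proves (b), and all of (c) except the limit of $\mathcal Q(u_j)$.

**Step 4: the curvature integrals.** The standard cylinder has $Q=0$, so $|Q_G|\le Ce^{-\tau}$ on the necks. Hence
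$$\int u_jQ_{G_j}d\mu_{G_j}\to\sum_a\int v_aQ_{\hat g_a}d\mu_{\hat g_a}.$$
On $\mathbb R^n$ we have $\Delta^m(-\log|x|)=\frac\sigma2\delta_0$. The top-order coefficients of $P_{g_a}$ differ from the Euclidean ones by $O(|x|)$. Therefore, as distributions on $Y_a$,
$$\big(Q_{g_a}-P_{g_a}\log\varrho\big)d\mu_{g_a}=Q_{\hat g_a}d\mu_{\hat g_a}+\frac\sigma2\sum_{p\text{ marked}}\delta_p .$$
Pairing with $v_a\in\mathcal N(P_{g_a})$ and summing over $a$ proves (c). The same computation with $u_j=1$ proves (a). ∎

## 4. Total Q-curvature on the sphere

**Lemma 2.** *On $S^n$, the functional $k$ is unbounded below. If $n\ge6$, it is also unbounded above.*

*Proof.* For the first claim, take connected sums of many copies of the metric in (F3) and use Proposition 1(a).

Let $n\ge6$. Consider the product of two three-dimensional space forms of curvatures $a_1,a_2$ and $m-3$ surfaces of curvature $a_3$. Its Q-curvature is a homogeneous polynomial $q(a_1,a_2,a_3)$ of degree $m$, symmetric in $a_1,a_2$. At $(-1,-1,-2)$ the product is Einstein, so $q$ has sign $(-1)^m$ there by (F2).

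We claim that $q>0$ at some point with $a_1<0$ and $a_2a_3\ne0$. If $m$ is even, the Einstein point will do. If $m$ is odd, choose $a$ with $a_1<0<a_2$, $a_3\neq0$ and $q(a)\ne0$. Since $q(-a_2,-a_1,-a_3)=-q(a)$, one of these two points works.

There is a closed orientable hyperbolic three-manifold $Z$ that fibres over the circle [14]. Let $\Sigma_0$ be its fibre. By the claim, there is a closed product $X=Z\times Z'\times\Sigma^{m-3}$ of orientable space forms whose metric $g$ has $k(g)>0$. It fibres over $\mathbb R/\mathbb Z$ with fibre $F=\Sigma_0\times Z'\times\Sigma^{m-3}$.

The manifold $F\times\mathbb R$ embeds in $\mathbb R^n$. To see this, use successively
$$\Sigma_0\times\mathbb R\subset\mathbb R^3,\qquad Z'\times\mathbb R^3\subset\mathbb R^6,\qquad \Sigma\times\mathbb R^j\subset\mathbb R^{j+2}.$$
For the middle inclusion, $Z'$ embeds in $\mathbb R^6$ by Whitney's theorem. As $Z'$ is parallelizable, the normal bundle is an oriented rank-three bundle with $w_2=0$ over a three-manifold, and so is trivial.

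Choose a metric $g'$ on $X$ that is a product $dt^2+g_F$ near the fibre over $0$ and equals $g$ near the fibre over $\frac12$. Take the part $F\times[0,N]$ of the infinite cyclic cover. Give it the lift of $g$ over $[\frac12,N-\frac12]$ and the lift of $g'$ elsewhere, and double it along $F\times\{N\}$. The result is a metric on $F\times[0,2N]$, equal to $dt^2+g_F$ near both ends, with
$$\int Q\,d\mu=2k(g')+2(N-1)k(g).$$
Fix a metric on $S^n$ equal to $dt^2+g_F$ near an embedded copy of $F$. Cut along $F$ and insert this cylinder. The manifold is still $S^n$, and $k\to+\infty$ as $N\to\infty$. ∎

Call $\kappa\in\mathbb R$ *flexible* if there is a segment $h^s$, $s\in[0,1]$, of nondegenerate metrics on $S^n$, all equal at one point, such that
$$k(h^0)-\sigma<\kappa<k(h^1)-\sigma .$$
In particular, a flexible $\kappa$ equals $k(h)-\sigma$ for some nondegenerate $h$.

**Lemma 3.** *All but countably many negative numbers are flexible. If $n\ge6$, all but countably many real numbers are flexible.*

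*Proof.* Let $h$ be a metric on $S^n$. After a diffeomorphism, it agrees with the round metric at one point. The segment from the round metric to $h$ contains only finitely many degenerate metrics, and these divide it into subsegments.

Let $\kappa$ lie strictly between $0$ and $k(h)-\sigma$, and differ from the values of $k-\sigma$ at those degenerate metrics. Then $k-\sigma-\kappa$ has opposite signs at the ends of some subsegment. Shrinking that subsegment slightly shows that $\kappa$ is flexible. Now apply Lemma 2. ∎

## 5. Proof of Theorem A for $n\ge6$

**Crossings exist on $M$.** As in [2], we use the Einstein factorization. The product $(\mathbb H^2)^m\cong\mathbb R^n$ has $\mathrm{Ric}=-g$, and its Laplacian has spectrum $[n/8,\infty)$. By (F2), $P$ is a monic polynomial in $\Delta$. Its largest root is simple and equals $\frac{n(n-2)}{4(n-1)}>\frac n8$. So $P$ has negative spectrum.

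Since $C_c^\infty$ is a core for the powers of $\Delta$ on a complete manifold, some compactly supported $\phi$ has $E(\phi,\phi)<0$. Choose a metric on $M$ containing many disjoint isometric copies of a ball around the support of $\phi$. This makes $i$ as large as we like. The index is lower semicontinuous, so it is also unbounded on regular metrics. By (C1), crossings exist.

**Choice of data.** Choose a crossing $g$ on $M$ for which $d=\nu(g)$ is *as small as possible*. Take $v\in\mathcal N(P_g)$ with minimum $v(p_1)=0$ and maximum $v(p_2)=1$. By Lemma 3 there are flexible $\kappa_1,\kappa_2$ with
$$k(g)+\kappa_1+\kappa_2=K,\qquad \mathcal Q(v)+\kappa_2>R .$$
Let $h$ be nondegenerate with $k(h)-\sigma=\kappa_1$, and let $h^s$ be a segment for $\kappa_2$. Take a reduction $\psi$ for $g$ of size $d$, supported away from $p_1,p_2$, and put $w=\ell(v)$.

Choose a segment $g^t$ as in (C2), constant at $p_1$ and $p_2$, on which $\psi$ remains a reduction. Let $v^t$ be the representative of $U_{g^t}w$ that vanishes at $p_1$, and put $\kappa(t)=K-k(g^t)-\kappa_1$. If the segment is close enough to $g$, then for all $t$
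$$k(h^0)-\sigma<\kappa(t)<k(h^1)-\sigma, \tag{5}$$
$$\int v^tQ_{g^t}\,d\mu_{g^t}+\kappa(t)\,v^t(p_2)>R\sup|v^t|. \tag{6}$$

Attach $(S^n,h)$ at $p_1$ and $(S^n,h^s)$ at $p_2$ to $(M,g^t)$, using the empty reduction on both spheres. This gives metrics $G_L(t,s)$ on $M$. Their $d\times d$ matrices $B_L(t,s)$ converge uniformly to $B_{g^t}$. Let $L$ be large.

**The whole kernel survives.** For $t\in\{0,1\}$, the matrix $B_{g^t}$ has rank $d-\nu_0(M)$. The rank of $B_L(t,s)$ is at least this by convergence, and at most this by the definition of $\nu_0(M)$. Hence $G_L(t,s)$ is regular, and $\operatorname{ind}B_L(t,s)=\operatorname{ind}B_{g^t}$.

The term $\operatorname{ind}(E|_{\ker\ell})$ in (2) is constant on each of the connected families $g^t$ and $G_L(t,s)$. So $G_L(0,s)$ and $G_L(1,s')$ have different indices for all $s,s'$.

By (5) and Proposition 1(a), the continuous function $k(G_L(t,s))-K$ on the square is negative on the side $s=0$ and positive on the side $s=1$. By a standard fact of plane topology, its zero set has a connected subset meeting both sides $t=0$ and $t=1$. By (C1), this subset contains a point $z_L$ such that $G_L(z_L)$ is a crossing.

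Minimality of $d$ gives $\nu(G_L(z_L))\ge d$. Therefore
$$B_L(z_L)=0,\qquad k(G_L(z_L))=K .$$

**Conclusion.** Take $L_j\to\infty$ with $z_{L_j}\to(t,s)$. Proposition 1(a) gives $k(h^s)-\sigma=\kappa(t)$. Apply Proposition 1(c) with $v_0=v^t$, $v_1\equiv0$ and $v_2\equiv v^t(p_2)$. Then $\mathcal Q(u_j)$ tends to the left side of (6), and $\sup|u_j|\to\sup|v^t|$. So $\mathcal Q(u_j)>R\sup|u_j|$ for large $j$. ∎

## 6. Proof of Theorem A for $n=4$

Here $\sigma=16\pi^2$ and $k\le\sigma$ on $S^4$, so nondegenerate spheres cannot add positive mass. We use degenerate spheres with $k$ close to $\sigma$ instead.

**Lemma 4.** *On a four-manifold $\nu_0=0$, and every degenerate metric is a limit of crossings with $\nu=1$.*

*Proof.* Let $g$ be degenerate. Fix a reduction of size $\nu(g)$, and regard $B$ as a form on $V=\mathcal N(P_g)/\mathbb R$. For a symmetric two-tensor $h$, expand
$$E_{ge^{sh}}=E_g+sE_1^h+s^2E_2^h+O(s^3).$$
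The Schur complement formula gives
$$B_{ge^{sh}}=sE_1^h|_V+s^2S^h+O(s^3),\qquad S^h(u,u)=E_2^h(u,u)+O\big(\|E_1^h(u,\cdot)\|_{\mathcal H^*}^2\big). \tag{7}$$

**Step 1: oscillating perturbations.** Let $e$ be a unit vector at a point $p$. Near $p$, choose a function $t$ with $dt\neq0$ and an orthonormal frame with $e_1=\nabla t/|\nabla t|$ and $e_4(p)=e$. For a cutoff function $\chi$, put
$$h=2\lambda^{-1}\chi\cos(\lambda t)\,A,\qquad A=e^2\otimes e^2-e^3\otimes e^3 .$$
We claim that for $u\in V$, as $\lambda\to\infty$,
$$\|E_1^h(u,\cdot)\|_{\mathcal H^*}\to0,\qquad E_2^h(u,u)\to\frac43\int\chi^2|dt|^2\Big(|du|^2-\tfrac32du(e_4)^2\Big)d\mu . \tag{8}$$

Since $P_gu=0$, the functional $E_1^h(u,\cdot)$ is represented by $P'u$, where $P'$ is the linearization of $P$ in the direction $h$. This involves at most three derivatives of $h$, and the terms with three are complete contractions of $\nabla^3h\otimes du$. Their coefficient of $\lambda^2$ vanishes, because $A$ is trace-free and annihilates $\nabla t$. So $P'u=\operatorname{Re}(a_\lambda e^{i\lambda t})$ with $a_\lambda=O(\lambda)$ in every $C^r$. Two integrations by parts give $\|P'u\|_{H^{-2}}=O(\lambda^{-1})$.

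By (F4) and an integration by parts, $E_2^h(u,u)$ is, for any $h$, the integral of a universal contraction of $\nabla h\otimes\nabla h\otimes du\otimes du$ plus terms that are $O(|h||\nabla h|+|h|^2)$. In particular it is a bounded quadratic form in $h\in H^1$. For our $h$ the lower-order terms tend to zero.

The universal term can be read off on a flat torus with a constant one-form in place of $du$. Take the metric
$$dt^2+e^{2f(t)}dx^2+e^{-2f(t)}dy^2+dz^2 .$$
Here $\Delta u=0$, the volume form does not depend on $f$, and $\mathrm{Ric}=\operatorname{diag}(-2f'^2,-f'',f'',0)$ in the natural orthonormal frame. The integrand in (F4) is therefore
$$-\tfrac43f'^2|du|^2+4f'^2u_t^2+2f''\big(e^{-2f}u_x^2-e^{2f}u_y^2\big).$$
After integration by parts, its part quadratic in $f$ is $\frac83f'^2(|du|^2-\frac32u_z^2)$. Since $\sin^2$ has mean $\frac12$, this proves (8).

**Step 2: superposition.** Put $F_{p,e}(u)=|du(p)|^2-\frac32du(e)^2$. Given finitely many pairs $(p_i,\xi_i)$, move the points slightly to make them distinct. Take tensors $h_i$ as in Step 1, with small disjoint supports and suitably normalized cutoffs. Let $h=\sum\sqrt{c_i}\,h_i$. By (7) and (8), we can make $S^h$ as close as we like to $\sum c_iF_{p_i,\xi_i}$, uniformly for bounded $c_i\ge0$.

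We can also arrange that $E_1^{h_i}|_V=0$ exactly. The linear map $h\mapsto E_1^h|_V$ has finite rank, and its value at $h_i$ tends to zero as $\lambda\to\infty$. Using a fixed right inverse on its image, we cancel this value by a correction that tends to zero in $C^\infty$. The $h_i$ are bounded in $H^1$, so the correction does not change the limit of $S^h$.

**Step 3: a simple crossing.** Choose a minimal set of points $p_1,\dots,p_r$ such that $u\mapsto(du(p_a))_a$ is injective on $V$. By minimality, some nonzero $u_1\in V$ has $du_1(p_a)=0$ for all $a\ge2$. Let $e$ be the unit vector in the direction of $\nabla u_1(p_1)$, and put
$$T_\theta(u)=\sum_a|du(p_a)|^2-\tfrac32\theta\,du(e)^2,\qquad0\le\theta\le1 .$$
Summing $F_{p,\xi}$ over an orthonormal basis gives $\frac52|du(p)|^2$. So $T_\theta$ is a combination of finitely many fixed forms $F_{p,\xi}$, with nonnegative coefficients continuous in $\theta$.

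The form $T_0$ is positive definite, every $T_\theta$ is positive definite on the hyperplane $du(e)=0$, and $T_1(u_1)<0$. These properties persist under uniformly small perturbations. By Step 2 and (7), they hold for $s^{-2}B_{ge^{sh(\theta)}}$, for a suitable continuous path $h(\theta)$ and all small $s\neq0$.

The path $ge^{sh(\theta)}$ therefore has $\nu\le1$ throughout, and its endpoints are nondegenerate and of different index. So $\nu_0=0$, and by (C1) the path contains a crossing with $\nu=1$. Let $s\to0$. ∎

**Lemma 5.** *For every $\delta>0$ there is a crossing $g$ on $S^4$ with $\nu(g)=1$ and $k(g)>\sigma-\delta$.*

*Proof.* By (F4) and Lemma 4, it suffices to find a degenerate metric with $\int|W|^2<4\delta$. We make the Weyl energy small by collapsing circles, an idea going back to Kobayashi [11].

By (F5), $S^4$ is the union of a truncated hyperbolic manifold $\Omega$ and five copies of $S^1\times D$, where $D$ is a solid torus. A hyperbolic cusp is conformal to a flat cylinder. So $\Omega$ has a locally conformally flat metric that is a flat product near $\partial\Omega$. Every diffeomorphism of $T^3$ is isotopic to an affine map, so we may take the gluing maps to be affine.

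Let $\Gamma$ be the convex set of metrics on $D$ that equal a fixed flat product on a fixed collar of $\partial D$. For $\beta\in\Gamma$ and $\eta>0$, give each $S^1\times D$ the metric $\eta^2d\theta^2+\beta$. Join it to $\Omega$ by a neck $T^3\times[0,\Lambda]$ with metric $dt^2+b_\eta(t/\Lambda)$. Here $b_\eta$ interpolates, by a fixed cutoff, between the two translation-invariant boundary metrics.

The resulting metric on $S^4$ has
$$\int|W|^2d\mu=\eta\,C_1(\beta)+\Lambda^{-3}C_2(\eta),$$
with $C_1$ and $C_2$ continuous. Choose $\eta$, and then $\Lambda$, continuously in $\beta$ so that this is less than $4\delta$. We obtain a connected family $g(\beta)$, $\beta\in\Gamma$.

Let $\Sigma$ be a closed orientable hyperbolic surface. For every $r$, some $\beta\in\Gamma$ contains an isometric copy of $\Sigma\times[0,r]$. For functions $u(t)$ compactly supported in $(0,r)$, regarded as functions on $S^1\times\Sigma\times[0,r]$, (F4) gives
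$$E(u,u)=C\int_0^r\big(u''^2-\tfrac43u'^2\big)dt,\qquad C>0.$$
The index of this form tends to infinity with $r$. So $i(g(\beta))$ is not constant, and some $g(\beta)$ is degenerate. ∎

**Proof of Theorem A for $n=4$.** Since $\nu_0(M)=0$ and $K<k^*(M)$, there is a nondegenerate $g_0$ on $M$ with $k(g_0)>K$. Choose an integer $N$ and then $\delta$ such that
$$4\pi^2N>R,\qquad 0<\delta<8\pi^2,\qquad N\delta<k(g_0)-K .$$

Let $g$ be given by Lemma 5, and take $v\in\mathcal N(P_g)$ with minimum $0$ and maximum $1$. We have $\mathcal Q(v)+\mathcal Q(1-v)=k(g)>8\pi^2$. Replacing $v$ by $1-v$ if necessary, we may assume $\mathcal Q(v)>4\pi^2$. Let $q$ be a zero of $v$. Take a reduction of size one, supported away from $q$, with $\ell(v)=1$.

The number $K-k(g_0)-N(k(g)-\sigma)$ is negative. By Lemma 3 it is a sum $\kappa_1+\kappa_2$ of flexible numbers. Let $h$ be nondegenerate with $k(h)-\sigma=\kappa_1$, and let $h^s$ be a segment for $\kappa_2$.

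By (C2) and (2), there is a segment $g^t$ near $g$, constant at $q$, with $B_{g^0}<0<B_{g^1}$. Let $v^t$ be the representative of $U_{g^t}1$ that vanishes at $q$. If the segment is close enough to $g$, then for all $t,t_1,\dots,t_N\in[0,1]$
$$\int v^tQ_{g^t}\,d\mu_{g^t}>4\pi^2\max_{t'}\sup|v^{t'}|, \tag{9}$$
$$k(h^0)-\sigma<K-k(g_0)-\sum_{a=1}^N\big(k(g^{t_a})-\sigma\big)-\kappa_1<k(h^1)-\sigma. \tag{10}$$

Attach to $(M,g_0)$ the $N$ spheres $(S^4,g^{t_a})$, each at its point $q$, together with $(S^4,h)$ and $(S^4,h^s)$. Use the empty reduction on the three nondegenerate pieces. This gives metrics $G_L(z)$ on $M$, for $z=(t_1,\dots,t_N,s)\in[0,1]^{N+1}$.

Put $w=(1,\dots,1)\in\mathbb R^N$ and consider the continuous map
$$z\longmapsto\big(B_{G_L(z)}w,\ k(G_L(z))-K\big)\in\mathbb R^{N+1}.$$
By Proposition 1(b), its first $N$ components converge uniformly to $B_{g^{t_1}},\dots,B_{g^{t_N}}$. Together with Proposition 1(a) and (10), this shows that for large $L$ the $a$-th component is negative on the face $z_a=0$ and positive on the face $z_a=1$, for every $a\le N+1$. By the Poincaré–Miranda theorem, the map has a zero $z_L$. In particular $k(G_L(z_L))=K$.

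Take $L_j\to\infty$ with $z_{L_j}$ convergent, and apply Proposition 1(c). The limit functions are $v^{t_a}$ on the first $N$ spheres and zero on the other pieces. By (9),
$$\lim\mathcal Q(u_j)=\sum_{a=1}^N\mathcal Q(v^{t_a})>4\pi^2N\max_a\sup|v^{t_a}|>R\lim\sup|u_j| .$$
So $\mathcal Q(u_j)>R\sup|u_j|$ for large $j$. ∎

## 7. Proofs of Theorems B and C

Fix $g\in c$. By the Fredholm alternative,
$$\{Q_g+P_g\omega:\omega\in C^\infty(M)\}=Q_g+\mathcal N(P)^\perp, \tag{11}$$
where the orthogonal complement is taken in $C^\infty(M)$.

**Proof of Theorem B.** We use a version of Stiemke's alternative. Let $V\subset C^\infty(M)$ be finite-dimensional, put $V_0=\{u\in V:uf\equiv0\}$, and let $\alpha\in V^*$. We claim that the following are equivalent.

1. There is a smooth $\rho>0$ with $\alpha(u)=\int uf\rho\,d\mu$ for all $u\in V$.
2. $\alpha$ vanishes on $V_0$, and $\alpha(u)>0$ for every $u\in V\setminus V_0$ with $uf\ge0$.

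Clearly 1 implies 2. Conversely, the functionals in 1 form a convex cone in $(V/V_0)^*$. This cone is open: we may replace $\rho$ by $\rho(1+u'f)$ for small $u'\in V$, and the form $\int uu'f^2\rho\,d\mu$ is definite on $V/V_0$.

Suppose $\alpha$ satisfies 2 but lies outside the cone. Separation gives $u\in V\setminus V_0$ with $\int uf\rho\,d\mu>\alpha(u)$ for all $\rho>0$. Concentrating and rescaling $\rho$ shows that $uf\ge0$ and $\alpha(u)\le0$. This contradicts 2.

For (i), take $V=\mathcal N(\mathcal Q)$ and $\alpha=0$, and note that the volume densities of metrics in $c$ are all the smooth positive densities. For (ii), take $V=\mathcal N(P)$ and $\alpha=\mathcal Q$, and use (11). ∎

**Proof of Theorem C.** We first find a metric in $c$ for which $P-nQ$ is invertible. Choose $H$ in the affine space (11) minimizing $\dim\ker(P_g-nH)$. Suppose this kernel contains some $\zeta\neq0$.

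For $X\in\mathcal N(P)^\perp$ and small $s$, the kernel of $P_g-n(H+sX)$ has constant dimension. So the orthogonal projection $\zeta_s$ of $\zeta$ onto it is smooth in $s$. Its derivative $\dot\zeta$ at $s=0$ is linear in $X$ and satisfies
$$(P_g-nH)\dot\zeta=nX\zeta. \tag{12}$$
Pairing with $\zeta$ gives $\int X\zeta^2d\mu=0$ for all such $X$, so $\zeta^2\in\mathcal N(P)$. The same argument applies at $H+sX$, so $\zeta_s^2\in\mathcal N(P)$. Hence $\zeta\dot\zeta\in\mathcal N(P)$.

The functions $X\in\mathcal N(P)^\perp$ supported in $\{\zeta\ne0\}$ form an infinite-dimensional space, while $\mathcal N(P)$ is finite-dimensional. So some such $X\ne0$ has $\zeta\dot\zeta=0$. Then $\dot\zeta$ vanishes on the open set $\{\zeta\neq0\}$, and (12) gives $X=0$, a contradiction.

Thus $P_g-nH$ is invertible. Write $H=Q_g+P_g\omega$ and replace $g$ by $e^{2\omega}g$. Then $P_g-nQ_g$ is invertible. Since $f$ changes sign, a constant rescaling of $g$ also gives $\min f<Q_g<\max f$.

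The map $\omega\mapsto e^{-n\omega}(Q_g+P_g\omega)$, from the Sobolev space $H^n$ to $L^2$, has derivative $P_g-nQ_g$ at $0$. So its image contains an $L^2$-neighbourhood of $Q_g$. The approximation theorem of Kazdan–Warner [15] says that a function with values in $[\min f,\max f]$ is an $L^2$-limit of functions $f\circ\Phi$, with $\Phi$ a diffeomorphism. Hence $e^{-n\omega}(Q_g+P_g\omega)=f\circ\Phi$ for some $\omega$ and $\Phi$. By elliptic regularity, $\omega$ is smooth. ∎
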